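\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Oc}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\sA}{\mathsf A}
\newcommand{\sE}{\mathsf E}
\newcommand{\sW}{\mathsf W}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\esssup}{ess\,sup}
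\DeclareMathOperator*{\essinf}{ess\,inf}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}}

\title[Regularity with temperature-dependent viscosity]
{Regularity for the Stokes--Fourier and Navier--Stokes--Fourier Systems
with Temperature-Dependent Viscosity in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The viscosity of a liquid depends on its temperature, and viscous
dissipation raises the temperature. We study this feedback for
three-dimensional incompressible flows. The viscosity and the heat
conductivity are smooth functions of the temperature, bounded above and
away from zero, and the viscosity has a limit at high temperature. This
covers the Arrhenius law with any activation energy. We prove that the
evolutionary Stokes--Fourier system has a unique global smooth solution
for all smooth periodic data. For the Navier--Stokes--Fourier system we
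prove the Caffarelli--Kohn--Nirenberg theorem: the singular set of a
suitable weak solution has zero one-dimensional parabolic Hausdorff
measure. We also obtain the local Ladyzhenskaya--Prodi--Serrin criteria,
including the endpoint $L^\infty_tL^3_x$, with no additional condition on
the temperature.

The proof uses the sign of the heat source twice. First, little energy can
be dissipated where the fluid is cold, so a velocity with large oscillation
sees only the limiting viscosity. Second, the truncated temperature is a
bounded supersolution, so at every point the viscosity is nearly constant
on all but boundedly many scales.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Heat-conducting incompressible fluids}

A sheared liquid heats up, and heating makes it less viscous. The
deformation may then concentrate in the hottest region and heat it
further. This mechanism, often called thermal runaway, has long been
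studied in shear flows \cite{Gruntfest,DH}. For a homogeneous
incompressible fluid the governing equations are
\begin{equation}\label{eq:sys}
\begin{cases}
\partial_tu+a\dv(u\otimes u)-\dv\bigl(2\nu(\theta)Du\bigr)+\nabla p=0,
 \qquad \dv u=0,\\
\partial_t\theta+b\dv(u\theta)-\dv\bigl(\kappa(\theta)\nabla\theta\bigr)
 =2\nu(\theta)|Du|^2 .
\end{cases}
\end{equation}
Here $u$ is the velocity, $Du=\frac12(\nabla u+\nabla u^T)$, $p$ is the
pressure, and $\theta\ge0$ is the temperature, measured from a lower bound
$T_*>0$ for the initial absolute temperature. The parameters $a,b$ belong
to $\{0,1\}$. The choice $a=b=1$ gives the Navier--Stokes--Fourier system.
The choice $a=0$ gives the evolutionary Stokes--Fourier system, with or
without transport of heat.

Throughout the paper we assume that, for some $\Lambda\ge1$,
\begin{equation}\label{eq:H}
\nu,\kappa\in C^\infty([0,\infty)),\qquad
\Lambda^{-1}\le\nu,\kappa\le\Lambda,\qquad
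\nu_\infty:=\lim_{s\to\infty}\nu(s)\ \text{ exists}.
\end{equation}
No restriction is placed on $\Lambda$ or on the derivatives of $\nu$ and
$\kappa$. The limit exists whenever $\nu$ is monotone. The main example is
the Arrhenius law $\nu(\theta)=\nu_\infty\exp\bigl(E/(T_*+\theta)\bigr)$
with arbitrary $E>0$.

\subsection{Weak solutions and regularity under structural restrictions}

The heat source in \eqref{eq:sys} is a priori only integrable. The
difficulties this causes for weak solutions are discussed by Lions
\cite[Section~3.4]{Lions} and Naumann \cite{Naumann}. Feireisl--M\'alek
\cite{FM} and Bul\'i\v cek--Feireisl--M\'alek \cite{BFM} constructed global
weak solutions for large data, on the torus and under Navier's slip
condition respectively. Their formulation combines the balance of total
energy with an inequality for the temperature or the entropy.

Much less is known about regularity. For the periodic Stokes--Fourier
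system with $a=b=0$, Bul\'i\v cek--Kaplick\'y--M\'alek \cite{BKM} proved
maximal $L^2$ regularity for a class of viscosities defined by bounds on
$\nu'/\nu$. In three dimensions this level of regularity is still
supercritical. In two dimensions, Bul\'i\v cek--M\'alek--Shilkin \cite{BMS}
obtained classical solutions under structural assumptions on the stress.
If viscous heating is dropped, the temperature obeys a maximum principle,
and Wang--Zhang \cite{WZ} proved global regularity for the resulting planar
Boussinesq system. See also Chaudhuri--Mucha--Piasecki--Yang \cite{CMPY}
for recent De Giorgi estimates of the temperature in heat-conducting flows.

\subsection{Partial regularity and the two scalings}

For the Navier--Stokes equations with constant viscosity,
Caffarelli--Kohn--Nirenberg \cite{CKN}, following Scheffer
\cite{Scheffer}, proved that a suitable weak solution is regular outside a
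set of zero one-dimensional parabolic Hausdorff measure $\mathcal P^1$.
Proofs by compactness were given by Lin \cite{Lin} and
Ladyzhenskaya--Seregin \cite{LS}. Local regularity under an integrability
condition on the velocity goes back to Serrin \cite{Serrin}, and the
endpoint case $L^\infty_tL^3_x$ is due to Escauriaza--Seregin--\v Sver\'ak
\cite{ESS}.

Viscous heating introduces a second scaling. When $a=b=0$, the system is
invariant under $(u,p,\theta)\mapsto(u,rp,\theta)(rx,r^2t)$. The
corresponding dimensionless dissipation on a parabolic cylinder $Q_r$ is
$r^{-3}\iint_{Q_r}|\nabla u|^2$, whereas the Navier--Stokes scaling gives
$r^{-1}\iint_{Q_r}|\nabla u|^2$. In this sense the thermal nonlinearity is
more supercritical than convection, and a direct smallness argument can
only be expected to bound the dimension of the singular set by three.
Moreover, $\nu(\theta)$ is a priori only bounded and measurable. Linear
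parabolic systems with such coefficients can blow up in finite time
\cite{Mooney}.

\subsection{The regularity question and the main results}

We address the following question.
\begin{quote}\itshape\bfseries
Can viscous heating produce singularities in a three-dimensional Stokes
flow, or enlarge the singular set allowed by the
Caffarelli--Kohn--Nirenberg theorem?
\end{quote}
Under \eqref{eq:H} the answer to both parts is no. For $z_0=(x_0,t_0)$
write $Q_r(z_0)=B_r(x_0)\times(t_0-r^2,t_0)$. We first fix the class of
weak solutions.

\begin{Def}\label{def:suitable}
Let $\Oc\subset\R^3\times\R$ be open. A triple $(u,p,\theta)$ with
$\theta\ge0$ is a \emph{suitable weak solution} of \eqref{eq:sys} in $\Oc$
if the following conditions hold.
\begin{enumerate}[label=(\roman*)]
\item Locally in $\Oc$, we have $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$,
$\ p,\theta\in L^{3/2}$, $\ \nabla\theta\in L^1$, and
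$\one_{\{\theta\le k\}}\nabla\theta\in L^2$ for every $k>0$.
\item The first line of \eqref{eq:sys} holds in distributions.
\item There is a Radon measure $\mu\ge2\nu(\theta)|Du|^2$ such that
\begin{align}
\partial_t\tfrac12|u|^2
 +\dv\bigl(\tfrac a2|u|^2u+pu-2\nu(\theta)(Du)u\bigr)&=-\mu,\label{eq:kin}\\
\partial_t\theta+\dv\bigl(bu\theta-\kappa(\theta)\nabla\theta\bigr)&=\mu.
\label{eq:heat}
\end{align}
\item If $h\in C^2([0,\infty))$ is concave and nondecreasing and $h'$ has
compact support, then
\begin{equation}\label{eq:ren}
\partial_th(\theta)+\dv\bigl(buh(\theta)-\kappa(\theta)\nabla h(\theta)\bigr)
\ge2\nu(\theta)h'(\theta)|Du|^2-\kappa(\theta)h''(\theta)|\nabla\theta|^2 .
\end{equation}
\end{enumerate}
A point of $\Oc$ is \emph{regular} if it has a neighborhood in which $u$,
$\theta$ and all their spatial derivatives are H\"older continuous.
Otherwise it is \emph{singular}.
\end{Def}

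Condition (iii) says that total energy is balanced and that kinetic energy
satisfies the local energy inequality, as in \cite{BFM}. Condition (iv) is
a family of entropy inequalities. Smooth solutions are suitable, and global
suitable weak solutions exist for all periodic data of finite energy
(Proposition~\ref{prop:exist}).

\begin{Thm}\label{thm:stokes}
Assume \eqref{eq:H}, and let $a=0$ and $b\in\{0,1\}$. For all
$u_0,\theta_0\in C^\infty(\T^3)$ with $\dv u_0=0$ and $\theta_0\ge0$,
system \eqref{eq:sys} has a unique smooth solution on
$\T^3\times[0,\infty)$ with these data and with mean-free pressure. If
$\mathcal E_0=\int_{\T^3}(\frac12|u_0|^2+\theta_0)$, then for all $k\ge0$
and $\tau>0$,
\begin{equation}\label{eq:uniform}
\sup_{t\ge\tau}\bigl(\|u(t)\|_{C^k}+\|\theta(t)\|_{C^k}\bigr)
\le C(k,\tau,\mathcal E_0,\nu,\kappa).
\end{equation}
Moreover, a suitable weak solution in any open set has no singular points.
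\end{Thm}

\begin{Rem}
Compared with \cite{BKM}, Theorem~\ref{thm:stokes} gives full regularity,
needs no bound on $\nu'/\nu$, and allows transport of heat. In place of
such a bound it assumes that $\nu$ has a limit.
\end{Rem}

\begin{Thm}\label{thm:ckn}
Assume \eqref{eq:H} and let $a=1$. There is $\eps_1=\eps_1(\Lambda)>0$ such
that, for every suitable weak solution in $\Oc$, each point $z_0\in\Oc$
with
\begin{equation}\label{eq:ckn}
\limsup_{r\downarrow0}\frac1r\iint_{Q_r(z_0)}|\nabla u|^2<\eps_1
\end{equation}
is regular. The singular set is relatively closed and has zero
$\mathcal P^1$ measure.
\end{Thm}

The next theorem shows that a singularity with scale-invariant bounds is
modeled on a singularity of the isothermal equations.

\begin{Thm}\label{thm:limit}
Assume \eqref{eq:H} and let $a=1$. Let $z_0$ be a singular point of a
suitable weak solution, and suppose that
$\limsup_{r\downarrow0}r^{-2}\iint_{Q_r(z_0)}|u|^3<\infty$. Then, along
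some sequence $r_k\downarrow0$, the fields
$r_ku(x_0+r_ky,t_0+r_k^2s)$ converge in $L^3(Q_1(0))$ to a suitable weak
solution $U$ of the Navier--Stokes equations with constant viscosity
$\nu_\infty$. The limit $U$ is unbounded in $Q_\rho(0)$ for every
$\rho\in(0,1]$.
\end{Thm}

\begin{Cor}\label{cor:lps}
Assume \eqref{eq:H} and let $a=1$. A point $z_0\in\Oc$ is regular for a
suitable weak solution if, for some $R>0$,
\[
u\in L^s_tL^q_x(Q_R(z_0)),\qquad \frac2s+\frac3q=1,\qquad 3\le q\le\infty .
\]
\end{Cor}

\begin{Rem}
To our knowledge, Theorem~\ref{thm:ckn} and Corollary~\ref{cor:lps} are the
first results of their kind that allow both viscous heating and a
temperature-dependent viscosity. They are interior statements. We do not
treat regularity at a wall, or viscosities that tend to zero or to
infinity.
\end{Rem}

All of these results follow from one local criterion. Let $[f]_r(t)$ denote
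the mean of $f(\cdot,t)$ over $B_r(x_0)$, and set
\begin{equation}\label{eq:Z}
\sZ(z_0,r)=r^{-2}\iint_{Q_r(z_0)}\bigl(|u|^3+|p-[p]_r|^{3/2}\bigr).
\end{equation}

\begin{Thm}\label{thm:local}
Assume \eqref{eq:H}. There are $\eps_*=\eps_*(\Lambda)>0$ and
$R_0=R_0(\nu,\Lambda)\in(0,1]$ with the following property. Let
$(u,p,\theta)$ be a suitable weak solution in $Q_R(z_0)$, with $R\le R_0$,
such that
\[
\sZ(z_0,R)+\iint_{Q_R(z_0)}\theta\le L<\infty,\qquad a\,\sZ(z_0,R)\le\eps_* .
\]
Then, for every $k\ge0$, the functions $\nabla^ku$ and $\nabla^k\theta$ are
H\"older continuous in $Q_{R/100}(z_0)$ and bounded there by
$C(k,L,R,\nu,\kappa)$.
\end{Thm}

For $a=0$ the smallness condition is void. For $a=1$ it does not involve
the temperature.

\subsection{Main ideas of the proof}

We follow an excess $\Phi(r)$, defined in \eqref{eq:Phi}, which measures
the oscillation of the velocity and the pressure on $Q_r$. It decays from
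one scale to the next if $(\nu(\theta)-\nu_0)Du$ is small compared with
$\Phi(r)/r$ for some constant $\nu_0$ (Lemma~\ref{lem:decay}). We verify
this condition in two different ways.

\step{(1) Large excess and the limiting viscosity.}
Dissipation in the cold region $\{\theta\le K\}$ raises a truncation of the
temperature that is bounded by $2K$. This gives
\[
r^{-3}\iint_{Q_{3r/4}\cap\{\theta\le K\}}|Du|^2
\le CK\Bigl(1+r\fint_{Q_r}|u|\Bigr).
\]
The left side is quadratic in $u$ and the right side is at most linear.
Hence, if $\Phi(r)$ is large, the cold region is negligible after
normalization, and we may take $\nu_0=\nu_\infty$. The excess therefore
stays bounded. This closes the gap between the two scalings: $u$ has
bounded mean oscillation, and transport of heat becomes subcritical.

\step{(2) Bounded excess and the temperature at a point.}
The infimum of the truncated temperature over $Q_r(z)$ increases to a
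finite limit as $r\downarrow0$. By the weak Harnack inequality, each scale
on which $\nu(\theta)$ is far from constant raises this infimum by a fixed
amount. So there are at most $N$ such scales, with $N$ independent of $z$.
At every other scale the excess decays, and $u$ is H\"older continuous.

Summing the weak Harnack inequality over scales is a device from the theory
of harmonic maps and diagonal systems; see Giaquinta--Hildebrandt \cite{GH}
and, for parabolic systems, Giaquinta--Struwe \cite{GS}. Shi--Wang--Yang
\cite[Proposition~4.1]{SWY} proved that the backward rescalings of a
bounded subsolution converge to a constant at every point. They combined
this with estimates that are uniform under normalization to obtain global
regularity for a chemotaxis--Stokes system. Proposition~\ref{prop:count}
is a quantitative version of that convergence for supersolutions with
measurable conductivity.

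\step{(3) Regularity of the temperature.}
Decay of the excess gives $\mu(Q_r)\le Cr^4$. An iteration of
Kilpel\"ainen--Mal\'y type \cite{KM} then shows that $\theta$ is bounded
and H\"older continuous, and linear theory completes the proof.

\smallskip
Section~\ref{sec:energy} contains the existence statements and the energy
estimates. Sections~\ref{sec:hot} and~\ref{sec:count} carry out (1) and
(2). Theorem~\ref{thm:local} is proved in Section~\ref{sec:local}, and the
other results in Section~\ref{sec:main}. Appendix~\ref{app:exist}
constructs the solutions, and Appendix~\ref{app:linear} lists the linear
estimates that we quote.

We write $\fint$ for a mean value and $(u)_r=\fint_{Q_r}u$. The center of a
cylinder is omitted when it is fixed. H\"older continuity refers to the
parabolic metric. Unless stated otherwise, $C$ depends only on $\Lambda$.

\section{Existence theory and local energy estimates}\label{sec:energy}

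\subsection{Smooth and weak solutions}

The following two statements are proved in Appendix~\ref{app:exist}.

\begin{Lem}\label{lem:lwp}
For data as in Theorem~\ref{thm:stokes}, system \eqref{eq:sys} has a unique
maximal smooth solution on $\T^3\times[0,T_{\max})$, and $\theta\ge0$. If
$T_{\max}<\infty$, then $\|(u,\theta)(t)\|_{H^3}$ is unbounded as
$t\uparrow T_{\max}$.
\end{Lem}

\begin{Prop}\label{prop:exist}
Let $u_0\in L^2(\T^3)$ be divergence free and let
$0\le\theta_0\in L^1(\T^3)$. There is a suitable weak solution in
$\T^3\times(0,\infty)$ such that, as $t\downarrow0$ outside a null set,
$u(t)\to u_0$ in $L^2$ and $\theta(t)\to\theta_0$ in distributions.
\end{Prop}

\subsection{Local energy estimates}

From here to the end of Section~\ref{sec:count}, $(u,p,\theta)$ is a
suitable weak solution in $\Oc$, and all cylinders have their closure in
$\Oc$. Define
\begin{equation}\label{eq:Phi}
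\Phi(z,r)=\Bigl(\fint_{Q_r(z)}|u-(u)_r|^3\Bigr)^{1/3}
+r\Bigl(\fint_{Q_r(z)}|p-[p]_r|^{3/2}\Bigr)^{2/3}.
\end{equation}
For $0<\lambda\le1$, enlarging the domain of integration gives
\begin{equation}\label{eq:trivial}
\Phi(\lambda r)\le2\lambda^{-7/3}\Phi(r),\qquad
|(u)_{\lambda r}-(u)_r|\le\lambda^{-5/3}\Phi(r).
\end{equation}
We denote by $\zeta$ a smooth function with values in $[0,1]$ that equals
$1$ on $Q_{3r/4}$, vanishes near the parabolic boundary of $Q_r$, and
satisfies $r|\nabla\zeta|+r^2|\nabla^2\zeta|+r^2|\partial_t\zeta|\le C$.
When we test with $\zeta$ or $\zeta^2$, we integrate up to an arbitrary
time $\tau$ outside a null set.

\begin{Lem}\label{lem:cacc}
Let $c\in\R^3$ and $v=u-c$. Then
\begin{equation}\label{eq:cacc}
\begin{aligned}
&\|v\|_{L^\infty_tL^2_x(Q_{3r/4})}^2+\iint_{Q_{3r/4}}|\nabla u|^2+\mu(Q_{3r/4})\\
&\qquad\le C\iint_{Q_r}\Bigl(\frac{|v|^2}{r^2}+\frac{a|v|^2|u|}{r}
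+\frac{|p-[p]_r||v|}{r}\Bigr).
\end{aligned}
\end{equation}
If $c=(u)_r$ and $ar\bigl(|(u)_r|+\Phi(r)\bigr)\le1$, the right side is at
most $Cr^3\Phi(r)^2$.
\end{Lem}

\begin{proof}
Subtract from \eqref{eq:kin} the scalar product of the momentum equation
with $c$. Since $\dv u=0$, we obtain
\[
\partial_t\tfrac12|v|^2
+\dv\bigl(\tfrac a2|v|^2u+(p-[p]_r)v-2\nu(\theta)(Du)v\bigr)=-\mu .
\]
Test with $\zeta^2$. As $\mu\ge2\Lambda^{-1}|Du|^2$, Young's inequality
bounds the viscous flux term by
$\frac12\iint\zeta^2\,d\mu+Cr^{-2}\iint_{Q_r}|v|^2$. Thus
$\int\zeta^2|v|^2(\tau)$, $\iint\zeta^2\,d\mu$ and $\iint\zeta^2|Du|^2$ are
bounded by the right side of \eqref{eq:cacc}. Korn's inequality
$\int|\nabla(\zeta v)|^2\le2\int|D(\zeta v)|^2$ gives the bound for
$\nabla u$. The last assertion follows from H\"older's inequality and
$(\fint_{Q_r}|u|^3)^{1/3}\le|(u)_r|+\Phi(r)$.
\end{proof}

For $K\ge1$, fix a smooth concave nondecreasing function $h_K$ with
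$h_K(s)=s$ on $[0,K]$ and $h_K$ constant on $[2K,\infty)$. Then
$0\le h_K\le2K$.

\begin{Lem}\label{lem:cold}
For every $K\ge1$,
\begin{equation}\label{eq:cold}
r^2\fint_{Q_{3r/4}}\one_{\{\theta\le K\}}|Du|^2
\le CK\Bigl(1+r\fint_{Q_r}|u|\Bigr).
\end{equation}
\end{Lem}

\begin{proof}
Let $h=h_K$ and $\tilde h(s)=\int_0^s\kappa h'$. Then
$0\le\tilde h\le2\Lambda K$ and
$\kappa(\theta)\nabla h(\theta)=\nabla\tilde h(\theta)$. Testing
\eqref{eq:ren} with $\zeta$ and using $h''\le0$, we get
\[
\iint_{t<\tau}2\nu(\theta)h'(\theta)|Du|^2\zeta
\le\int h(\theta)\zeta\Big|_{t=\tau}
-\iint_{t<\tau}\Bigl(h(\theta)(\partial_t\zeta+bu\cdot\nabla\zeta)
+\tilde h(\theta)\Delta\zeta\Bigr).
\]
The right side is at most $CK\bigl(r^3+r^{-1}\iint_{Q_r}|u|\bigr)$.
\end{proof}

\section{Excess decay and the high-temperature regime}\label{sec:hot}

\subsection{A decay lemma}

The next lemma adapts the compactness argument of \cite{Lin,LS}. It asks
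only that the viscosity be close to a constant where dissipation takes
place.

\begin{Lem}\label{lem:decay}
There are $\vartheta\in(0,\frac14]$ and $\eta\in(0,1]$, depending only on
$\Lambda$, with the following property. Suppose that
\begin{equation}\label{eq:small}
ar\bigl(|(u)_r|+\Phi(r)\bigr)\le\eta
\end{equation}
and that, for some $\nu_0\in[\Lambda^{-1},\Lambda]$,
\begin{equation}\label{eq:frozen}
r\fint_{Q_{3r/4}}|\nu(\theta)-\nu_0|\,|Du|\le\eta\,\Phi(r).
\end{equation}
Then $\Phi(\vartheta r)\le\vartheta^{1/2}\Phi(r)$.
\end{Lem}

\begin{proof}
Fix $\vartheta\le\frac14$, to be chosen at the end. Suppose that the
conclusion fails for a sequence of solutions, coefficients and cylinders
that satisfy the hypotheses with $\eta_k\to0$ and with constants
$\nu_0=\nu_k\to\bar\nu$. By \eqref{eq:trivial}, $\Phi(r)>0$ along the
sequence.

\step{Step 1: Normalization.}
In the variables $(x,t)=(x_0+ry,t_0+r^2s)$ define
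\[
v_k=\frac{u-(u)_r}{\Phi(r)},\qquad q_k=\frac{r(p-[p]_r)}{\Phi(r)} .
\]
Then $\|v_k\|_{L^3(Q_1)}+\|q_k\|_{L^{3/2}(Q_1)}\le C$, $\dv v_k=0$, and
\begin{equation}\label{eq:vk}
\partial_sv_k-\nu_k\Delta v_k+\nabla q_k=\dv G_k,\qquad
G_k=2(\nu(\theta)-\nu_k)Dv_k-ar\,v_k\otimes u .
\end{equation}
By Lemma~\ref{lem:cacc}, the norm of $v_k$ in
$L^\infty_sL^2_y\cap L^2_sH^1_y(Q_{3/4})$ is at most $C$. Hence the first
term of $G_k$ is bounded in $L^2(Q_{3/4})$. It tends to zero in
$L^1(Q_{3/4})$ by \eqref{eq:frozen}. By \eqref{eq:small}, the second term
has $L^{3/2}$ norm at most $C\eta_k$. Therefore $G_k\to0$ in
$L^{3/2}(Q_{3/4})$.

\step{Step 2: The velocity.}
By \eqref{eq:vk}, $\partial_sv_k$ is bounded in
$L^{3/2}_sW^{-1,3/2}_y(Q_{3/4})$. Also, $v_k$ is bounded in
$L^{10/3}(Q_{3/4})$. By the Aubin--Lions lemma we may assume that
$v_k\to v$ in $L^3(Q_{3/4})$ and $q_k\rightharpoonup q$ in $L^{3/2}(Q_1)$.
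The limit solves the homogeneous Stokes system with viscosity $\bar\nu$ in
$Q_{3/4}$. Lemma~\ref{lem:stokes}(i) gives $|\nabla v|+|\nabla^2v|\le C$ in
$Q_{3/8}$. Since $q$ is harmonic in $y$, the norm of
$\partial_sv=\bar\nu\Delta v-\nabla q$ in $L^{3/2}_sL^\infty_y(Q_{3/8})$ is
at most $C$. So the oscillation of $v$ on $Q_\vartheta$ is at most
$C\vartheta^{2/3}$, and
\[
\limsup_{k\to\infty}
\Bigl(\fint_{Q_\vartheta}|v_k-(v_k)_\vartheta|^3\Bigr)^{1/3}
\le C\vartheta^{2/3}.
\]

\step{Step 3: The pressure.}
We have $\Delta q_k=\dv\dv G_k$. Put
$q_k'=\Delta^{-1}\dv\dv(\one_{B_{3/4}}G_k)$. By the Calder\'on--Zygmund
inequality, $q_k'\to0$ in $L^{3/2}(Q_{3/4})$. The function
$q_k''=q_k-q_k'$ is harmonic in $B_{3/4}$, so
\[
\sup_{B_\vartheta}|q_k''(s)-[q_k'']_\vartheta(s)|
\le C\vartheta\|q_k''(s)\|_{L^{3/2}(B_{3/4})}.
\]
Consequently
\[
\limsup_{k\to\infty}\vartheta
\Bigl(\fint_{Q_\vartheta}|q_k-[q_k]_\vartheta|^{3/2}\Bigr)^{2/3}
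\le C\vartheta^2\vartheta^{-4/3}=C\vartheta^{2/3}.
\]
Steps 2 and 3 give $\limsup\Phi(\vartheta r)/\Phi(r)\le C\vartheta^{2/3}$,
with $C$ independent of $\vartheta$. This is a contradiction if $\vartheta$
was chosen with $C\vartheta^{2/3}<\vartheta^{1/2}$.
\end{proof}

\subsection{Boundedness of the excess}

Fix $\vartheta$ and $\eta$ as in Lemma~\ref{lem:decay}. Set
$A_0=2\vartheta^{-5/3}$ and
\[
X(r)=r\bigl(|(u)_r|+A_0\Phi(r)\bigr).
\]
Note that $aX(r)\le\eta$ implies \eqref{eq:small}, and that
$r\fint_{Q_r}|u|\le X(r)$.

\begin{Prop}\label{prop:bmo}
There are $M\ge1$ and $R_0\in(0,1]$, depending only on $\nu$ and $\Lambda$,
with the following property. Let $r_0\le R_0$, $aX(r_0)\le\eta$ and
$r_j=\vartheta^jr_0$. Then, for all $j\ge0$,
\begin{equation}\label{eq:bmo}
aX(r_j)\le\eta,\qquad \Phi(r_j)\le\Phi(r_0)+2M\bigl(2+X(r_0)\bigr)^{1/2}.
\end{equation}
\end{Prop}

\begin{proof}
\step{Step 1: One scale.}
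Suppose that $aX(r)\le\eta$. Given $\delta>0$, choose $K\ge1$ with
$|\nu-\nu_\infty|\le\delta$ on $[K,\infty)$. We use Lemma~\ref{lem:cacc} on
$\{\theta>K\}$ and Lemma~\ref{lem:cold} on $\{\theta\le K\}$. With the
Cauchy--Schwarz inequality they give
\[
r\fint_{Q_{3r/4}}|\nu(\theta)-\nu_\infty|\,|Du|
\le C_0\delta\,\Phi(r)+C_0K^{1/2}(1+X(r))^{1/2},
\]
where $C_0=C_0(\Lambda)$. Fix $\delta=\eta/(2C_0)$ and the corresponding
$K$. If
\[
\Phi(r)\ge2C_0\eta^{-1}K^{1/2}(1+X(r))^{1/2},
\]
then \eqref{eq:frozen} holds with $\nu_0=\nu_\infty$, and
Lemma~\ref{lem:decay} gives $\Phi(\vartheta r)\le\frac12\Phi(r)$. If not,
we use \eqref{eq:trivial}. In both cases
\begin{equation}\label{eq:onestep}
\Phi(\vartheta r)\le\tfrac12\Phi(r)+M(1+X(r))^{1/2},\qquad M=M(\nu,\Lambda)\ge1.
\end{equation}

\step{Step 2: Iteration.}
By \eqref{eq:trivial},
$|(u)_{\vartheta r}|\le|(u)_r|+\frac12A_0\Phi(r)$. Together with
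\eqref{eq:onestep} this yields
\[
X(\vartheta r)\le\vartheta X(r)+A_0Mr(1+X(r)).
\]
Let $R_0=\eta/(4A_0M)$. For $r\le R_0$ we obtain
$X(\vartheta r)\le\frac12X(r)+\frac\eta4\le\max\{X(r),\eta\}$. By
induction, $X(r_j)\le\max\{X(r_0),\eta\}$ and $aX(r_j)\le\eta$ for all $j$.
Hence \eqref{eq:onestep} holds at every $r_j$, and summing a geometric
series gives \eqref{eq:bmo}.
\end{proof}

\section{The temperature at a point}\label{sec:count}

\subsection{Growth of the infimum}

\begin{Lem}\label{lem:growth}
For each $\gamma\in(0,1)$ there are $\sigma,\delta\in(0,\frac14)$,
depending only on $\gamma$ and $\Lambda$, with the following property. Let
$w=h_K(\theta)$, $m(r)=\essinf_{Q_r}w$ and $\|u\|_{L^6(Q_r)}\le U$. If
$d>0$ and
\[
|\{w\ge m(r)+d\}\cap Q_r|\ge\gamma|Q_r|,
\]
then
\begin{equation}\label{eq:growth}
m(\sigma r)\ge m(r)+\delta d-CKUr^{1/6}.
\end{equation}
\end{Lem}

\begin{proof}
Regard $\mathcal L=\partial_t-\dv(\kappa(\theta)\nabla\,\cdot\,)$ as a
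linear operator with a measurable coefficient. By \eqref{eq:ren}, we have
$\mathcal Lw\ge-\dv(buw)$. Let $V$ solve $\mathcal LV=\dv(buw)$ in $Q_r$
with zero data on the parabolic boundary. By Lemma~\ref{lem:scalar}(ii),
\[
e:=\|V\|_{L^\infty(Q_r)}\le CKUr^{1/6}.
\]
The function $W=w+V+e-m(r)$ is a nonnegative bounded weak supersolution of
$\mathcal L$, and $W\ge d$ on a set of measure at least $\gamma|Q_r|$.

Choose $\sigma$ so small that the cylinder
$B_{(1-\sigma)r}\times(t_0-(1-\sigma)r^2,t_0-\sigma r^2)$ omits at most
$\frac\gamma2|Q_r|$ of the measure of $Q_r$. The mean of $W$ over this
cylinder is at least $\gamma d/2$. Lemma~\ref{lem:scalar}(i) gives
$W\ge\delta d$ in $Q_{\sigma r}$. Hence $w\ge m(r)+\delta d-2e$ there.
\end{proof}

\subsection{Counting the scales on which the viscosity oscillates}

\begin{Prop}\label{prop:count}
Let $\rho\le1$, $\|u\|_{L^6(Q_\rho)}\le U$, $\rho_j=\vartheta^j\rho$ and
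$0<\eps<1$. There is $N=N(\eps,U,\nu,\Lambda)$ such that, for all but at
most $N$ integers $j\ge0$,
\begin{equation}\label{eq:good}
\min_{\nu_0\in[\Lambda^{-1},\Lambda]}
\fint_{Q_{\rho_j}}|\nu(\theta)-\nu_0|^2\le\eps^2 .
\end{equation}
\end{Prop}

\begin{proof}
Choose $K\ge1$ with $|\nu-\nu_\infty|\le\eps/6$ on $[K,\infty)$. Choose
$d>0$ such that $|\nu(s)-\nu(s')|\le\eps/6$ whenever $s,s'\in[0,2K]$ and
$|s-s'|\le d$. Put $\gamma=\eps^2/(2\Lambda^2)$, and let
$w,m,\sigma,\delta$ be as in Lemma~\ref{lem:growth}. At each point either
$w=\theta$, or both $w$ and $\theta$ are at least $K$. Thus
$|\nu(\theta)-\nu(w)|\le\eps/3$.

Call $j$ \emph{bad} if
$|\{w\ge m(\rho_j)+d\}\cap Q_{\rho_j}|\ge\gamma|Q_{\rho_j}|$. If $j$ is not
bad, take $\nu_0=\nu(m(\rho_j))$. Then $|\nu(\theta)-\nu_0|\le\eps/2$
outside a subset of $Q_{\rho_j}$ of relative measure less than $\gamma$.
So the mean in \eqref{eq:good} is at most
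$\eps^2/4+\Lambda^2\gamma\le\eps^2$.

It remains to count the bad indices. Choose $j_0$ such that the error term
in \eqref{eq:growth} is at most $\delta d/2$ for $r\le\vartheta^{j_0}$, and
choose an integer $l$ with $\vartheta^l\le\sigma$. The sequence $m(\rho_j)$
is nondecreasing and lies in $[0,2K]$. Therefore
\[
\sum_{j\ge0}\bigl(m(\rho_{j+l})-m(\rho_j)\bigr)\le2Kl .
\]
By \eqref{eq:growth}, each bad $j\ge j_0$ contributes at least $\delta d/2$
to this sum. We may take $N=j_0+4Kl/(\delta d)$.
\end{proof}

\section{The local regularity criterion}\label{sec:local}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $R_0$ be as in Proposition~\ref{prop:bmo}. In this proof, cylinders
without a displayed center have center $z_0$, and $C$ may depend on $L$,
$R$, $\nu$ and $\kappa$. For $z\in Q_{R/2}$ and $r\le R/2$, the closure of
$Q_r(z)$ lies in $Q_R$, so the preceding sections apply to $Q_r(z)$. Put
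$r_j=\vartheta^jR/2$.

\step{Step 1: Bounded mean oscillation of the velocity.}
For $z\in Q_{R/2}$, H\"older's inequality gives
\[
X(z,r_0)\le C(\Lambda)\bigl(\sZ(z_0,R)^{1/3}+\sZ(z_0,R)^{2/3}\bigr).
\]
Choose $\eps_*=\eps_*(\Lambda)$ so that the right side is at most $\eta$
when $\sZ(z_0,R)\le\eps_*$. Then $aX(z,r_0)\le\eta$ for both values of $a$.
Proposition~\ref{prop:bmo} and \eqref{eq:trivial} yield
\begin{equation}\label{eq:step1}
aX(z,r_j)\le\eta\quad(j\ge0),\qquad \Phi(z,r)\le C\quad(0<r\le R/2),
\end{equation}
uniformly in $z\in Q_{R/2}$.

Consider the parabolic cube
$(x_0+(-R/4,R/4)^3)\times(t_0-R^2/16,t_0)$. A subcube
$(x+(-\ell,\ell)^3)\times(t-\ell^2,t)$ lies in $Q_{2\ell}(x,t)$. By
\eqref{eq:step1}, the mean oscillation of $u$ on it is at most $C$; the
case $t=t_0$ follows by continuity of the integrals. The John--Nirenberg
inequality for parabolic cubes now gives
\begin{equation}\label{eq:L6}
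\|u\|_{L^6(Q_{R/4})}\le C .
\end{equation}

\step{Step 2: H\"older continuity of the velocity.}
Let $z\in Q_{R/8}$. Since $r_1\le R/8$, we have
$Q_{r_1}(z)\subset Q_{R/4}$. By \eqref{eq:L6} and
Proposition~\ref{prop:count}, inequality \eqref{eq:good} holds on
$Q_{r_j}(z)$ for all but at most $N$ indices $j\ge1$, with $N$ independent
of $z$. For such an index, \eqref{eq:step1} and Lemma~\ref{lem:cacc} give
\[
r_j\fint_{Q_{3r_j/4}(z)}|\nu(\theta)-\nu_0|\,|Du|
\le C(\Lambda)\,\eps\,\Phi(z,r_j)
\]
for a suitable $\nu_0$. Fix $\eps$ with $C(\Lambda)\eps\le\eta$. Then
Lemma~\ref{lem:decay} gives
$\Phi(z,r_{j+1})\le\vartheta^{1/2}\Phi(z,r_j)$. For $j=0$ and for the
exceptional indices we use \eqref{eq:trivial}. It follows that
$\Phi(z,r_j)\le C\vartheta^{j/2}$. By \eqref{eq:trivial} and
Lemma~\ref{lem:cacc},
\begin{equation}\label{eq:morrey}
\Phi(z,r)\le Cr^{1/2},\qquad
\mu(Q_r(z))+\iint_{Q_r(z)}|\nabla u|^2\le Cr^4
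\end{equation}
for all $z\in Q_{R/8}$ and $r\le R/4$. By Campanato's characterization, $u$
is bounded and H\"older continuous in $Q_{R/8}$, with norm at most $C$.

\step{Step 3: Boundedness of the temperature.}
Let $Q_r(z)$ have its closure in $Q_{R/8}$. Let $k\ge0$ and $d>0$, and put
\[
J=\fint_{Q_r(z)}(\theta-k)_++r .
\]
Choose a convex function $B\in C^2([0,\infty))$ that vanishes on $[0,k]$
and satisfies
\[
\operatorname{supp}B''\subset[k,k+3d],\qquad \int B''=1,\qquad
B''\ge\frac1{3d}\ \text{ on }[k+d,k+2d].
\]
The function $h(s)=s-B(s)$ is admissible in \eqref{eq:ren}. Subtracting
\eqref{eq:ren} from \eqref{eq:heat}, we get
\[
\partial_tB(\theta)+\dv(buB(\theta))-\Delta\tilde B(\theta)
+\kappa(\theta)B''(\theta)|\nabla\theta|^2\le\mu,
\qquad \tilde B(s)=\int_0^s\kappa B' .
\]
Here $0\le B(s)\le(s-k)_+$ and $0\le\tilde B(s)\le\Lambda(s-k)_+$.

Let $g=\min\{(\theta-k-d)_+,d\}$. Then $g^2\le6dB(\theta)$ and
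$|\nabla g|^2\le3dB''(\theta)|\nabla\theta|^2$. We test with $\zeta$ and
use \eqref{eq:morrey} and the bound for $u$. This gives
\[
\|g\|^2_{L^\infty_tL^2_x(Q_{r/2}(z))}+\iint_{Q_{r/2}(z)}|\nabla g|^2
\le Cd\,r^3J .
\]
By the parabolic Sobolev inequality,
$\iint_{Q_{r/2}(z)}g^{10/3}\le Cr^5(dJ)^{5/3}$. Since $g=d$ on
$\{\theta>k+2d\}$, we conclude that
\[
|\{\theta>k+2d\}\cap Q_{r/2}(z)|\le C(J/d)^{5/3}|Q_{r/2}|
\qquad\text{for all }d>0 .
\]
Integrating over $d\ge\frac12PJ$, with a large constant $P$, we obtain
\begin{equation}\label{eq:KM}
\fint_{Q_{r/2}(z)}(\theta-k-PJ)_+\le CP^{-2/3}J\le\tfrac12J .
\end{equation}

Now define $k_0=k$ and
\[
J_i=\fint_{Q_{2^{-i}r}(z)}(\theta-k_i)_++2^{-i}r,\qquad k_{i+1}=k_i+PJ_i .
\]
By \eqref{eq:KM}, $J_{i+1}\le\frac12J_i+2^{-i-1}r$. Hence
$\sum_iJ_i\le4J_0$. In particular $J_i\to0$ and $k_i\le k+4PJ_0$. If $z$ is
a Lebesgue point of $\theta$, it follows that $\theta(z)\le k+4PJ_0$.

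Given any cylinder $Q_r(z)\subset Q_{R/8}$, we apply this bound with radius
$r/2$ at the Lebesgue points in $Q_{r/2}(z)$. The result is
\begin{equation}\label{eq:sup}
\esssup_{Q_{r/2}(z)}\theta
\le k+C_1\Bigl(\fint_{Q_r(z)}(\theta-k)_++r\Bigr),\qquad k\ge0,
\end{equation}
with $C_1\ge1$. Taking $z=z_0$, $r=R/8$ and $k=0$, we find that
$\theta\le C$ in $Q_{R/16}$.

\step{Step 4: H\"older continuity of the temperature.}
Let $z\in Q_{R/32}$ and $r\le R/32$. Let $m(r)$ and $\omega(r)$ be the
essential infimum and the essential oscillation of $\theta$ on $Q_r(z)$.
Put $k=m(r)+\omega(r)/2$ and $\gamma=1/(2C_1)$.

If $|\{\theta>k\}\cap Q_r(z)|\le\gamma|Q_r|$, then \eqref{eq:sup} gives
$\omega(r/2)\le\frac34\omega(r)+C_1r$. Otherwise we apply
Lemma~\ref{lem:growth} with $d=\omega(r)/2$ and with $K\ge1$ an upper bound
for $\theta$ in $Q_{R/16}$, so that $w=\theta$. It gives
$m(\sigma r)\ge m(r)+\frac\delta2\omega(r)-Cr^{1/6}$. In both cases
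\[
\omega(\sigma r)\le\bigl(1-\tfrac\delta2\bigr)\omega(r)+Cr^{1/6}.
\]
Iteration gives $\omega(r)\le Cr^\alpha$ for some $\alpha\in(0,\frac16)$.
Thus $u$ and $\theta$ are $\alpha$-H\"older continuous in $Q_{R/32}$, with
norm at most $C$.

\step{Step 5: Boundedness of the velocity gradient.}
Fix $z\in Q_{R/64}$. Put $\rho_i=2^{-i}R/64$, $Q^i=Q_{\rho_i}(z)$ and
$\phi_i=(\fint_{Q^i}|\nabla u|^2)^{1/2}$. By \eqref{eq:morrey},
$\phi_0\le C$. With $\nu_0=\nu(\theta(z))$ we have
\[
\partial_tu-\nu_0\Delta u+\nabla p=\dv G,\qquad
G=2(\nu(\theta)-\nu_0)Du-a\bigl(u\otimes u-u(z)\otimes u(z)\bigr).
\]
By Step~4,
\[
\Bigl(\fint_{Q^i}|G|^2\Bigr)^{1/2}\le C2^{-i\alpha}(1+\phi_i).
\]
Let $v=\mathcal S[\one_{Q^0}G]$, in the notation of
Lemma~\ref{lem:stokes}(ii). Then $u-v$ solves the homogeneous Stokes system
in $Q^0$, and its $L^\infty_tL^2_x$ norm is at most $C$. By
Lemma~\ref{lem:stokes}(i), $|\nabla(u-v)|\le C$ in $Q^1$.

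To estimate $\nabla v$ on $Q^i$, $i\ge1$, split $Q^0$ into $Q^{i-1}$ and
the shells $Q^l\setminus Q^{l+1}$, $0\le l\le i-2$. For the part of $G$ in
$Q^{i-1}$ we use the $L^2$ estimate of Lemma~\ref{lem:stokes}(ii). The
$l$-th shell has parabolic distance at least $\rho_{l+2}$ from $Q^i$. By
\eqref{eq:oseen}, its contribution to $|\nabla v|$ on $Q^i$ is at most
$C\fint_{Q^l}|G|$. Hence
\[
\phi_i\le C+C\sum_{l=0}^{i-1}2^{-l\alpha}(1+\phi_l),\qquad i\ge1 .
\]
The discrete Gronwall inequality gives $\phi_i\le C$ for all $i$. By
Lebesgue's theorem, $|\nabla u|\le C$ almost everywhere in $Q_{R/64}$.

\step{Step 6: Higher derivatives.}
We work on finitely many nested cylinders between $Q_{R/64}$ and
$Q_{R/100}$ for each order of differentiation. Since $u$ and $\nabla u$ are
bounded, we may mollify the momentum equation, multiply it by the mollified
velocity, and pass to the limit. Comparison with \eqref{eq:kin} shows that
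$\mu=2\nu(\theta)|Du|^2$. Thus $\theta$ is a bounded weak solution of the
second equation of \eqref{eq:sys}, with a H\"older continuous conductivity
and a bounded source. By Lemma~\ref{lem:scalar}(iii), $\nabla\theta$ is
H\"older continuous.

Now $\nu(\theta)$ is Lipschitz in $x$. Taking the curl of the momentum
equation, we find that $\Omega=\curl u$ satisfies
\begin{equation}\label{eq:vort}
\begin{gathered}
\partial_t\Omega_k=\partial_j\bigl(\nu(\theta)\partial_j\Omega_k+F_{kj}\bigr),\\
F_{kj}=2\epsilon_{kli}\,\partial_l\nu(\theta)\,(Du)_{ij}
+a(u_k\Omega_j-u_j\Omega_k).
\end{gathered}
\end{equation}
Since $F$ is bounded, $\Omega$ is H\"older continuous by
Lemma~\ref{lem:scalar}(iii).

Suppose that the spatial derivatives of $\Omega$ up to order $n$, and of
$\theta$ up to order $n+1$, are H\"older continuous. From
$-\Delta u=\curl\Omega$ we get $u\in L^\infty_tC^{n+1,\beta}_x$ for some
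$\beta>0$. Interpolation with the H\"older continuity of $u$ in time shows
that the spatial derivatives of $u$ up to order $n+1$ are H\"older
continuous in $(x,t)$. Differentiate \eqref{eq:vort} $n$ times and the
temperature equation $n+1$ times. Each resulting equation has the form
$\partial_tW=\dv(c\nabla W+\tilde F)$, where $W$ is bounded, $\tilde F$ is
H\"older continuous, and $c$ is $\nu(\theta)$ or $\kappa(\theta)$. By
Lemma~\ref{lem:scalar}(iii), $\nabla W$ is H\"older continuous. This
completes the induction. All bounds depend only on $n$, $L$, $R$, $\nu$ and
$\kappa$.
\end{proof}

\begin{Rem}\label{rem:shift}
Let $R\le R_0$, let the closure of $Q_R(z_0)$ lie in $\Oc$, and suppose
that $a\sZ(z_0,R)<\eps_*$. The same inequality holds at $(x_0,t_0+\tau)$
for small $\tau>0$. The cylinder $Q_{R/100}(x_0,t_0+\tau)$ is then a
neighborhood of $z_0$, so $z_0$ is a regular point.
\end{Rem}

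\section{Proofs of the main results}\label{sec:main}

\subsection{Global regularity for the Stokes--Fourier system}

\begin{proof}[Proof of Theorem~\ref{thm:stokes}]
The statement on suitable weak solutions is Remark~\ref{rem:shift} with
$a=0$. Let $(u,p,\theta)$ be the maximal solution from Lemma~\ref{lem:lwp}.
Integration over $\T^3$ gives
\[
\int_{\T^3}\bigl(\tfrac12|u|^2+\theta\bigr)(t)=\mathcal E_0,\qquad
\int_0^{T_{\max}}\!\!\int_{\T^3}|\nabla u|^2\le\Lambda\mathcal E_0 .
\]
Since $\Delta p=\dv\dv(2\nu(\theta)Du)$, we also have
$\|p(t)\|_{L^2}\le C\|\nabla u(t)\|_{L^2}$.

Let $0<\tau<T_{\max}$ and $R=\min\{R_0,\sqrt\tau\}$. These bounds and the
parabolic Sobolev inequality give
\[
\sZ(z_0,R)+\iint_{Q_R(z_0)}\theta\le L(\mathcal E_0,R,\Lambda)
\]
for all $x_0$ and all $t_0\in[\tau,T_{\max})$. Theorem~\ref{thm:local} gives
the bound \eqref{eq:uniform} for $\tau\le t<T_{\max}$. By
Lemma~\ref{lem:lwp}, $T_{\max}=\infty$.
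\end{proof}

\subsection{Partial regularity for the Navier--Stokes--Fourier system}

Let $a=1$ and fix $z_0\in\Oc$. For small $r$ write $\sZ(r)=\sZ(z_0,r)$ and
\begin{gather*}
\sA(r)=\frac1r\|u\|^2_{L^\infty_tL^2_x(Q_r)},\qquad
\sE(r)=\frac1r\iint_{Q_r}|\nabla u|^2,\\
\sY(r)=\frac1{r^2}\iint_{Q_r}|u-[u]_r|^3,\qquad
\sW(r)=\frac1r\iint_{Q_r}|\nu(\theta)-\nu_\infty|^2|Du|^2 .
\end{gather*}
Clearly $\sW\le\Lambda^2\sE$. Lemma~\ref{lem:cacc} with $c=0$ and the
Gagliardo--Nirenberg inequality give
\begin{equation}\label{eq:AE}
\sA(r/2)+\sE(r/2)\le C(1+\sZ(r)),\qquad
\sY(r)\le C\sA(r)^{3/4}\sE(r)^{3/4}.
\end{equation}

\begin{Lem}\label{lem:Z}
For $0<\lambda\le\frac12$,
\begin{equation}\label{eq:Ziter}
\sZ(\lambda r)\le C\lambda\,\sZ(r)+C\lambda^{-2}\bigl(\sY(r)+\sW(r)^{3/4}\bigr).
\end{equation}
\end{Lem}

\begin{proof}
Let $\tilde u=u-[u]_r$. At almost every time,
\[
\int_{B_{\lambda r}}|u|^3\le C\lambda^3\int_{B_r}|u|^3+C\int_{B_r}|\tilde u|^3 .
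\]
Since $\dv u=0$, we have $\Delta p=\dv\dv G$ with
$G=2(\nu(\theta)-\nu_\infty)Du-\tilde u\otimes\tilde u$. Let
$p'=\Delta^{-1}\dv\dv(\one_{B_r}G)$. Then $p-[p]_r-p'$ is harmonic in
$B_r$. The mean value property and the Calder\'on--Zygmund inequality give
\[
\int_{B_{\lambda r}}|p-[p]_{\lambda r}|^{3/2}
\le C\lambda^3\int_{B_r}|p-[p]_r|^{3/2}+C\int_{B_r}|G|^{3/2}.
\]
Integrate both inequalities in time, and note that H\"older's inequality
gives $r^{-2}\iint_{Q_r}|G|^{3/2}\le C(\sY(r)+\sW(r)^{3/4})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ckn}]
Assume \eqref{eq:ckn}, so that $\sE(r)\le\eps_1$ for all small $r$. Apply
\eqref{eq:Ziter} at radius $r/2$ and use \eqref{eq:AE}. We get
\[
\sZ(\lambda r/2)\le C\lambda\,\sZ(r)+C\lambda^{-2}\eps_1^{3/4}(1+\sZ(r)).
\]
Fix $\lambda$ with $C\lambda\le\frac14$. Then fix $\eps_1$ with
$C\lambda^{-2}\eps_1^{3/4}\le\frac14\min\{1,\eps_*\}$. This gives
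$\sZ(\lambda r/2)\le\frac12\sZ(r)+\frac14\eps_*$. By iteration,
$\sZ(R)<\eps_*$ for arbitrarily small $R$. By Remark~\ref{rem:shift}, $z_0$
is regular.

The singular set is relatively closed by definition. At each of its points
$\limsup_{r\downarrow0}\sE(r)\ge\eps_1$. Since $|\nabla u|^2$ is locally
integrable, the set of such points is $\mathcal P^1$-null by the Vitali
covering argument of \cite[Section~6]{CKN}.
\end{proof}

\subsection{Blow-up limits and velocity criteria}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
\step{Step 1: Scale-invariant bounds.}
We use the hypothesis only through its consequence
\begin{equation}\label{eq:weakhyp}
\sY(r/2)\le M_1(1+\sZ(r))^{3/4}\qquad\text{for all small }r,
\end{equation}
with some $M_1\ge1$. By \eqref{eq:AE}, \eqref{eq:Ziter} and
\eqref{eq:weakhyp},
\[
\sZ(\lambda r/2)\le C\lambda\,\sZ(r)+CM_1\lambda^{-2}(1+\sZ(r))^{3/4}.
\]
For a fixed small $\lambda$, Young's inequality gives
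$\sZ(\lambda r/2)\le\frac12\sZ(r)+C(M_1,\Lambda)$. Hence $\sZ$, $\sA$ and
$\sE$ are bounded by some $M_2$ for all small $r$.

Splitting the cylinder at $\theta=K$ and applying Lemma~\ref{lem:cold} on
$Q_{4r/3}$, we obtain
\[
\sW(r)\le M_2\sup_{s\ge K}|\nu(s)-\nu_\infty|^2+CKr^2\bigl(1+M_2^{1/3}\bigr).
\]
Let $r\downarrow0$ and then $K\to\infty$. It follows that
\begin{equation}\label{eq:W0}
\lim_{r\downarrow0}\sW(r)=0 .
\end{equation}

\step{Step 2: The limit.}
Let $u^r=ru$ and $p^r=r^2(p-[p]_r)$, evaluated at $(x_0+ry,t_0+r^2s)$. On
$Q_1(0)$ these families are bounded in $L^\infty_sL^2_y\cap L^2_sH^1_y$ and
in $L^{3/2}$, respectively. As in Lemma~\ref{lem:decay}, there is a
sequence $r_k\downarrow0$ along which $u^{r_k}\to U$ in $L^3$,
$\nabla u^{r_k}\rightharpoonup\nabla U$ in $L^2$, and
$p^{r_k}\rightharpoonup\Pi$ in $L^{3/2}$.

By \eqref{eq:W0}, $(\nu(\theta)-\nu_\infty)Du^{r_k}\to0$ in $L^2(Q_1(0))$.
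Hence $(U,\Pi)$ solves the Navier--Stokes equations with viscosity
$\nu_\infty$. From \eqref{eq:kin} and weak lower semicontinuity,
\[
\partial_s\tfrac12|U|^2+\dv\bigl((\tfrac12|U|^2+\Pi)U-2\nu_\infty(DU)U\bigr)
+2\nu_\infty|DU|^2\le0 .
\]
For divergence-free fields,
$2|DU|^2-\dv(2(DU)U)=|\nabla U|^2-\frac12\Delta|U|^2$. So this is the usual
local energy inequality.

\step{Step 3: Persistence of the singularity.}
We argue as for constant viscosity; compare \cite{RS}. Suppose that
$|U|\le M_3$ in $Q_{\rho_0}(0)$. For $\rho\le\rho_0$, strong convergence
gives $\limsup_k\sY(\rho r_k)\le CM_3^3\rho^3$. By \eqref{eq:Ziter} and
\eqref{eq:W0},
\[
\limsup_{k\to\infty}\sZ(\lambda\rho r_k)
\le C\lambda M_2+C\lambda^{-2}M_3^3\rho^3 .
\]
Choose first $\lambda$ and then $\rho$ so that the right side is less than
$\eps_*$. By Remark~\ref{rem:shift}, $z_0$ is regular. This contradicts the
hypothesis.
\end{proof}

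\begin{proof}[Proof of Corollary~\ref{cor:lps}]
Suppose that $z_0$ is singular, and let $n(r)=\|u\|_{L^s_tL^q_x(Q_r)}$. By
H\"older's inequality,
\begin{equation}\label{eq:lps}
\frac1{r^2}\iint_{Q_r}|u|^3\le
\begin{cases}
Cn(r)^3,& s\ge3,\\
C\sA(r)^{(3-s)/2}n(r)^s,& 2\le s<3 .
\end{cases}
\end{equation}
In view of \eqref{eq:AE}, this implies \eqref{eq:weakhyp}. The preceding
proof shows that $\sA$ is bounded, and it produces a limit $U$ that is
unbounded in every $Q_\rho(0)$.

If $q>3$, then $s<\infty$ and $n(r)\to0$. By \eqref{eq:lps}, $U=0$, a
contradiction. If $q=3$, then $U\in L^\infty_tL^3_x(Q_1(0))$. By
\cite[Theorem~1.4]{ESS}, a distributional solution of the Navier--Stokes
equations in a backward cylinder, with velocity in
$L^\infty_tL^3_x\cap L^2_tH^1_x$ and pressure in $L^{3/2}$, is H\"older
continuous on the closure of a smaller concentric backward cylinder. This
is again a contradiction.
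\end{proof}

\appendix

\section{Construction of solutions}\label{app:exist}

\begin{proof}[Proof of Lemma~\ref{lem:lwp}]
Extend $\nu$ and $\kappa$ smoothly to $\R$, keeping positive upper and
lower bounds. Let $w=(u,\theta)$ be a Fourier--Galerkin approximation with
divergence-free velocity. For an integer $m\ge3$, apply $\partial^\beta$,
$|\beta|\le m$, and test with $\partial^\beta w$.

By Moser's product, commutator and composition estimates, the following
quantities are bounded by $C_m(\|w\|_{W^{1,\infty}})\|w\|_{H^m}$: the $L^2$
norms of $[\partial^\beta,\nu(\theta)]Du$ and
$[\partial^\beta,\kappa(\theta)]\nabla\theta$, and the $H^{m-1}$ norms of
$u\cdot\nabla w$ and $\nu(\theta)|Du|^2$. Each is paired with a term
bounded by $\|w\|_{H^{m+1}}$. Korn's and Young's inequalities give
\[
\frac{d}{dt}\|w\|_{H^m}^2+c\|\nabla w\|_{H^m}^2
\le C_m(\|w\|_{W^{1,\infty}})\|w\|_{H^m}^2 .
\]
Since $H^3\subset W^{1,\infty}$, all $H^m$ norms are bounded on an interval
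whose length depends only on a bound for $\|w(0)\|_{H^3}$. Passing to the
limit gives a smooth solution and the continuation criterion. Uniqueness
follows from the $L^2$ estimate for the difference of two smooth solutions.
The maximum principle gives $\theta\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
We combine the retarded mollification of \cite{CKN} with the estimates used
in \cite{FM,BFM}.

\step{Step 1: Approximation.}
Let $\varrho_\eps\ge0$ be a smooth kernel of unit mass, supported in
$\{|x|<\eps,\ \eps<t<2\eps\}$. Write $\bar f=\varrho_\eps*f$, where $f$ is
extended by zero to $t<0$. With mollified data, solve
\begin{align*}
\partial_tu_\eps+a\bar u_\eps\cdot\nabla u_\eps
-\dv\bigl(2\nu(\bar\theta_\eps)Du_\eps\bigr)+\nabla p_\eps&=0,
\qquad\dv u_\eps=0,\\
\partial_t\theta_\eps+b\bar u_\eps\cdot\nabla\theta_\eps
-\dv\bigl(\kappa(\bar\theta_\eps)\nabla\theta_\eps\bigr)
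&=2\nu(\bar\theta_\eps)|Du_\eps|^2=:\mu_\eps .
\end{align*}
The coefficients on $[0,(n+1)\eps]$ are smooth and are determined by the
solution on $[0,n\eps]$. So a global smooth solution, with
$\theta_\eps\ge0$, is obtained by solving linear problems successively.

\step{Step 2: Compactness.}
The integral $\int(\frac12|u_\eps|^2+\theta_\eps)$ is conserved, and
$\mu_\eps$ is bounded in $L^1$. On bounded time intervals, $u_\eps$ is
bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x\subset L^{10/3}$, and the
mean-free pressure is bounded in $L^{5/3}$. Testing the second equation
with $1-(1+\theta_\eps)^{-\lambda}$ gives
\[
\iint\frac{|\nabla\theta_\eps|^2}{(1+\theta_\eps)^{1+\lambda}}\le C_\lambda,
\qquad\lambda>0 .
\]
By the interpolation argument of Boccardo--Gallou\"et \cite{BG},
$\theta_\eps$ is bounded in $L^q$ for $q<\frac53$, and $\nabla\theta_\eps$
is bounded in $L^q$ for $q<\frac54$. The time derivatives are bounded in
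$L^1_tH^{-3}_x$.

By the Aubin--Lions--Simon lemma, along a subsequence
$u_\eps,\bar u_\eps\to u$ in $L^3$ and
$\theta_\eps,\bar\theta_\eps\to\theta$ in $L^{3/2}$, and also almost
everywhere. The gradients and the pressure converge weakly, and $\mu_\eps$
converges to a measure $\mu$.

\step{Step 3: The limit.}
These convergences suffice to pass to the limit in the momentum equation
and in the approximate versions of \eqref{eq:kin} and \eqref{eq:heat}. The
approximate version of \eqref{eq:ren} is an equality, and its left side
converges in distributions. The three fields
\[
\nu(\bar\theta_\eps)^{1/2}Du_\eps,\qquad
\bigl(\nu(\bar\theta_\eps)h'(\theta_\eps)\bigr)^{1/2}Du_\eps,\qquad
\bigl(-\kappa(\bar\theta_\eps)h''(\theta_\eps)\bigr)^{1/2}\nabla\theta_\eps
\]
converge weakly in $L^2$ to the corresponding expressions in $(u,\theta)$.
Lower semicontinuity gives $\mu\ge2\nu(\theta)|Du|^2$ and \eqref{eq:ren}.
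The weighted gradient bound gives
$\one_{\{\theta\le k\}}\nabla\theta\in L^2$.

Finally, $u$ is weakly continuous with $u(0)=u_0$ and
$\|u(t)\|_{L^2}\le\|u_0\|_{L^2}$. Hence $u(t)\to u_0$ in $L^2$. For almost
every $t$, the mass $\mu_\eps(\T^3\times(0,t))$ converges to
$\frac12(\|u_0\|_{L^2}^2-\|u(t)\|_{L^2}^2)$, which tends to zero with $t$.
Integrating the temperature equation over $(0,t)$ against a smooth function
of $x$ now shows that $\theta(t)\to\theta_0$.
\end{proof}

\section{Linear estimates}\label{app:linear}

\begin{Lem}\label{lem:stokes}
Let $\nu_0\in[\Lambda^{-1},\Lambda]$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $H\in L^\infty_tL^2_x(Q_r)$ is divergence free and
$\partial_tH-\nu_0\Delta H+\nabla q=0$ in $Q_r$ for some distribution $q$,
then
$\|\nabla^kH\|_{L^\infty(Q_{r/2})}\le C(k,r,\Lambda)\|H\|_{L^\infty_tL^2_x(Q_r)}$
for all $k\ge0$.
\item Let $G\in L^2(\R^3\times(t_1,t_2))$, and let $v=\mathcal S[G]$ be the
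divergence-free energy solution of
$\partial_tv-\nu_0\Delta v+\nabla q=\dv G$ with $v(t_1)=0$. Then
$\|v\|_{L^\infty_tL^2_x}+\|\nabla v\|_{L^2}\le C\|G\|_{L^2}$. Outside the
support of $G$,
\begin{equation}\label{eq:oseen}
|\nabla v(x,t)|\le C\int_{t_1}^t\!\int_{\R^3}
\frac{|G(y,s)|}{(|x-y|+\sqrt{t-s})^5}\,dy\,ds .
\end{equation}
\end{enumerate}
\end{Lem}

Part (i) holds because $\curl H$ is caloric and $-\Delta H=\curl\curl H$;
see \cite{Serrin}. Part (ii) is the energy inequality together with the
pointwise bounds for the Oseen tensor \cite{Solonnikov}.

\begin{Lem}\label{lem:scalar}
Let $c(x,t)$ be measurable with $\Lambda^{-1}\le c\le\Lambda$, and let
$\mathcal L=\partial_t-\dv(c\nabla\,\cdot\,)$ on $Q_r=Q_r(x_0,t_0)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $0\le W\in L^\infty\cap L^2_tH^1_x(Q_r)$, $\mathcal LW\ge0$ and
$0<\sigma<\frac14$, then
\[
\fint_{B_{(1-\sigma)r}\times(t_0-(1-\sigma)r^2,\,t_0-\sigma r^2)}W
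\le C(\sigma,\Lambda)\essinf_{Q_{\sigma r}}W .
\]
\item If $g\in L^6(Q_r)$, the weak solution of $\mathcal LV=\dv g$ with zero
data on the parabolic boundary satisfies
$\|V\|_{L^\infty}\le Cr^{1/6}\|g\|_{L^6(Q_r)}$.
\item Let $W\in L^\infty\cap L^2_tH^1_x$ solve $\mathcal LW=\dv F+f$, where
$F$ and $f$ are bounded. Then $W$ is H\"older continuous. If $c$ and $F$
are H\"older continuous, so is $\nabla W$. Both statements hold with
estimates on $Q_{r'}$ for every $r'<r$. If $c$ is Lipschitz in $x$, it is
enough that $W$ be a bounded distributional solution.
\end{enumerate}
\end{Lem}

Part (i) is the weak Harnack inequality \cite{Moser,Trudinger}. Part (ii)
follows by scaling from \cite[Chapter~III, \S7]{LSU}. Part (iii) consists
of the De Giorgi--Nash estimate \cite[Chapter~III, \S10]{LSU} and the
Schauder estimate in divergence form \cite[Chapter~IV]{Lieberman}. For its
last sentence, mollify in $x$. The commutator
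$(c\nabla W)_\eps-c\nabla W_\eps$ is bounded by
$C\|\nabla c\|_\infty\|W\|_\infty$. The Caccioppoli inequality for $W_\eps$
then shows that $\nabla W$ is locally square integrable.

\end{document}
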